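# Sums and ratios: the exponent 3/2, and a new sum–product estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite set $A\subset\mathbb C^\times$ satisfies $|A+A|\,|A/A|\ge |A|^{3-o(1)}$. The exponent 3 is optimal, and the inequality raises the sum–ratio exponent from slightly above $4/3$ to $3/2$. We deduce the "few products, many sums" inequality $|A\pm A|\,|AA|^2\ge|A|^{4-o(1)}$. For real sets we also deduce $\max(|A+A|,|AA|)\ge|A|^{35/26-o(1)}$. The main inequality is proved with entropy and the product formula, without incidence geometry.

## 1. Introduction

The sum–product problem of Erdős and Szemerédi asks how small $A+A$ and $AA$, or $A+A$ and $A/A$, can be simultaneously.

### Previous results

For real sets, Elekes [El] proved $|A+A||AA|\gg|A|^{5/2}$, and Solymosi [So] proved $|A+A|^2|AA|\ge|A|^{4-o(1)}$. Both inequalities also hold with $A/A$ in place of $AA$. Solymosi's gives the exponent $4/3$ for $\max(|A+A|,|AA|)$.

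Konyagin and Shkredov [KS] passed $4/3$. Further improvements are due, among others, to Rudnev and Stevens [RS], Bloom [Bl] and Cushman [Cu]. The best exponent I know of, even for integers, is
$$\frac{135}{101}=\frac43+\frac1{303},$$
due to Zhang, Wang and Zeng [ZWZ]. The known exponents for ratio sets, and for complex sets [BL], are likewise only slightly above $4/3$. In the other direction, Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] showed that the real sum–product exponent is less than 2.

The "few products, many sums" problem concerns sets with $|AA|=M|A|$ and $M$ small. Olmezov, Semchankau and Shkredov [OSS] give, up to logarithms,
$$|A+A|\gg M^{-7/5}|A|^{8/5},\qquad |A-A|\gg M^{-5/3}|A|^{5/3}.$$
Mudgal [Mu] proved $|A+A|\gg M^{-C}|A|^2$ with a large absolute constant $C$. His proof uses bounds for unit equations and the weak polynomial Freiman–Ruzsa theorem [GGMT].

### New results

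Write $r_{A/B}(\lambda)=\#\{(a,b)\in A\times B:a/b=\lambda\}$, and similarly for other operations.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $A,B\subset\mathbb C^\times$ be finite and nonempty, and put*
$$m=\min(|A|,|B|),\qquad n=\max(|A|,|B|),\qquad \Theta=e^{C\sqrt{\log n}}.$$
*Then at least $|A||B|/\Theta$ pairs $(a,b)\in A\times B$ satisfy $r_{A/B}(a/b)\le\Theta|A+B|/m$. Consequently*
$$|A+B|\,|A/B|\ge\Theta^{-2}\,m\,|A||B|.$$

Taking $B=\pm A$ gives
$$|A\pm A|\,|A/A|\ge|A|^{3-o(1)},\qquad \max(|A\pm A|,|A/A|)\ge|A|^{3/2-o(1)}.$$
The first inequality is sharp for both arithmetic and geometric progressions. Ruzsa's triangle inequality $|A/A|\le|AA|^2/|A|$ gives the following.

**Corollary 2.** *If $A\subset\mathbb C$ is finite and $|AA|\le M|A|$, then $|A\pm A|\ge M^{-2}|A|^{2-o(1)}$.*

**Theorem 3.** *Every finite $A\subset\mathbb R$ satisfies $|A+A|\,|AA|\ge|A|^{35/13-o(1)}$. In particular*
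$$\max(|A+A|,|AA|)\ge|A|^{\frac43+\frac1{78}-o(1)}.$$

The exponent $3/2$ is obtained only for ratios. The argument does not reach it for products.

### The method

Section 2 finds a group $\Gamma$ with $n^{o(1)}$ generators that accounts for nearly all the multiplicity of a typical ratio $a/b$. The coset $(a-b)\Gamma$ then contains about $r_{A/B}(a/b)$ elements of $A-B$. Section 3 shows that these differences occupy about $m$ cosets or more. Multiplying the two counts gives Theorem 1.

The idea of Section 3 is as follows. Suppose $z-w$ and $z'-w$ lie in one coset of $\Gamma$. A prime that divides $z-w$ and does not occur in $\Gamma$ also divides $z-z'$. By the product formula, $z$ and $z'$ must then be at least as far apart as $z$ and $w$ in total over the other places. But by Cauchy–Schwarz, two points in the same class of a partition are on average no further apart than independent points. The small rank of $\Gamma$ lets us refine the partition and make this inequality strict.

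Several ideas have precedents.

- The repulsion between $z$ and $z'$ is a gap principle of Mumford's type, as in [BS].
- I recall the use of random grids with the product formula from OpenAI's 2026 work on pinned distances. I also recall a related positivity argument from the 2026 solution of the Erdős–Turán problem on primes dividing pairwise sums. These two attributions are from memory, and no result from either work is used.
- Proposition 4 is in the spirit of the structure theorems of Bateman and Katz [BK] and Cohen [Co].
- Section 5 builds on [So], [KS], [RS] and the incidence count in [OSS, §4].

Logarithms are natural, and implied constants are absolute. We use standard facts about Shannon entropy $H$ and mutual information $I$, and the following two theorems.

**Bilu's theorem** [Bi]. *Let $\gamma_j$ be distinct nonzero algebraic numbers whose absolute logarithmic Weil heights tend to $0$. For every bounded continuous function $f$ on $\mathbb C^\times$, the mean of $f$ over the conjugates of $\gamma_j$ tends to its mean over the unit circle.*

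**The Szemerédi–Trotter theorem** [ST]. *Any $p$ points and $l$ lines in $\mathbb R^2$ have $O((pl)^{2/3}+p+l)$ incidences.*

## 2. A group that accounts for typical multiplicities

This section uses additive notation.

**Proposition 4.** *Let $A,B$ be finite nonempty subsets of an abelian group, let $n=\max(|A|,|B|)\ge2$, and let $0<\eta<1$. There are a number $R$ with $2\le R\le\eta^{-2}e^{O(\sqrt{\log n})}$, and a subgroup $\Gamma$ with at most $R$ generators, such that all but at most $\eta|A||B|$ pairs $(a,b)\in A\times B$ satisfy*
$$\#\{\gamma\in\Gamma:(a+\gamma,b+\gamma)\in A\times B\}\ge r_{A-B}(a-b)/R.\tag{2.1}$$

*Proof.* Let $\nu$ be the average of the uniform measures on $A,-A,B,-B$. Let $N_K$ denote a sum of $K$ independent samples from $\nu$, independent of all other variables. Put
$$J=\lceil\sqrt{\log n}\,\rceil,\quad K_0=\lceil8\eta^{-1}\log^2n\rceil,\quad K_{j+1}=2K_j+1,\quad D=\lceil400\eta^{-1}n^{2/J}\rceil .$$

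**Choice of $\Gamma$.** Start with the trivial group. Whenever adjoining at most $D$ generators decreases $\sum_{j<J}H(N_{K_j}\bmod\Gamma)$ by more than 1, adjoin them. The sum is initially at most $K_J\log(4n)$. So the process ends with at most $DK_J\log(4n)$ generators. Put
$$R=\max\bigl(DK_J\log(4n),\,2D/\eta\bigr),$$
which has the stated size.

Let $N=N_{K_j}$ with $j<J$. We claim that if $X$ is finitely supported and gives each coset of $\Gamma$ probability at most $1/D$, then
$$I(X;X+N)\ge\log D-1.\tag{2.2}$$
Write bars for reduction modulo $\Gamma$. By data processing, the left side is at least $H(\bar X+\bar N)-H(\bar N)$. The law of $\bar X$ is a convex combination of uniform laws on $D$-element sets, so by concavity we may assume it is one of these. Let $\Gamma'$ be generated by $\Gamma$ and representatives of these $D$ cosets. Then
$$H(\bar X+\bar N)=H(N\bmod\Gamma')+H(\bar X+\bar N\mid N\bmod\Gamma')\ge H(\bar N)-1+\log D,$$
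which proves (2.2).

**The exceptional pairs.** Suppose more than $\eta|A||B|$ pairs fail (2.1). Discard each failing pair whose difference $d$ is shared by fewer than $\eta\,r_{A-B}(d)/2$ failing pairs. At least $\eta|A||B|/2$ failing pairs remain. Let $(X,Y)$ be uniform on them, so that $I(X;Y)\le\log(2/\eta)$.

Given $X-Y$, the variable $X$ gives each coset of $\Gamma$ probability at most $2/(\eta R)\le1/D$. Thus, for $K=K_j$ with $j<J$,
$$I(X;X+N_K\mid X-Y)\ge\log D-1.\tag{2.3}$$

Define
$$f(K)=I(X;X+N_K)+I(Y;Y+N_K)\in[0,2\log n].$$
Let $T=(X+N_K,\,Y+N_K')$ with independent noises, and let $\Sigma=X-Y+N_K-N_K'$. Subadditivity of entropy gives $I(X,Y;T)\le f(K)$. Since $\Sigma$ is a function of $T$,
$$I(X-Y;T)\ge I(X-Y;\Sigma)=I(X,Y;\Sigma)\ge I(X;\Sigma)+I(Y;\Sigma)-I(X;Y).$$
Therefore
$$
\begin{aligned}
I(X;X+N_K\mid X-Y)&\le I(X,Y;T)-I(X-Y;T)\\
&\le f(K)-I(X;\Sigma)-I(Y;\Sigma)+\log(2/\eta).
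\end{aligned}\tag{2.4}
$$

**The noise hides the dependence between $X$ and $Y$.** We use the classical form of the convex-split argument of [ADJ]. Given $X=x$, the variable $-Y$ is uniform on a set of some size $d_x$. It therefore has a density $\rho_x\le4|B|/d_x$ with respect to $\nu$.

Put $k=2K+1$, and permute the $k$ summands of $\Sigma-x$ at random. Their joint density with respect to $\nu^{k}$ becomes $k^{-1}\sum_i\rho_x(\xi_i)$. By computing its variance, this density is within $(4|B|/(kd_x))^{1/2}$ of 1 in $L^1(\nu^k)$. Also $\mathbb E(|B|/d_X)\le2/\eta$.

It follows that we can couple $(X,\Sigma)$ with a copy $(X,\Sigma')$ of $(X,X+N_k)$, keeping the same $X$, so that $\mathbb P(\Sigma\ne\Sigma')\le1/\log n$. Conditioning on whether $\Sigma=\Sigma'$ gives
$$H(X\mid\Sigma)\le\log2+H(X\mid\Sigma')+1.$$
Thus $I(X;\Sigma)\ge I(X;X+N_{2K+1})-2$. The same argument applies to $Y$ and $-\Sigma$.

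Now (2.3) and (2.4) give
$$\log D\le f(K_j)-f(K_{j+1})+\log(2/\eta)+5 .$$
Averaging over $j<J$ yields $D\le2e^5\eta^{-1}n^{2/J}$, contrary to the choice of $D$. ∎

## 3. Differences occupy many cosets

**Proposition 5.** *Let $\eta_0=1/200$, and let $C_0$ be a sufficiently large absolute constant. Let $A,B$ be finite nonempty subsets of a number field $\mathbb K$, and put $m=\min(|A|,|B|)$. Let $\Gamma_0\le\Gamma_1\le\mathbb K^\times$ have at most $r_0$ and $r_1$ generators respectively, where $2\le r_0\le r_1$. Put*
$$\eta_1=r_0^{-C_0},\qquad L=(r_1/\eta_1)^{C_0}.$$
*Then the following cannot hold for both $i=0$ and $i=1$: there is a union $U_i$ of at most $m/L$ cosets of $\Gamma_i$ such that $a-b\in U_i$ for all but at most $\eta_i|A||B|$ pairs $(a,b)\in A\times B$.*

Two groups are needed because the gain comes from $\Gamma_0$ and is polynomial in $1/r_0$. The larger group makes the exceptional set smaller than this gain.

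Suppose that $U_0$ and $U_1$ both exist. In particular $m\ge L$. Write $\eta=\eta_1$ and $\tau=\eta^2/(18r_1)$. For large $C_0$, the number $\eta$ is as small as we wish, and
$$r_0L^{-1/4}\le\eta\tau^2.\tag{3.1}$$

### 3.1. Preparations

Regard $A$ and $B$ as disjoint labelled sets. The *partners* of an element are the elements of the other set.

Delete every element for which, for some $i$, the condition $a-b\in U_i$ fails for more than a proportion $4\eta_i$ of its partners. At least half of each set remains. Keep the names $A,B,m$ for the new sets and their minimum size. Now each $U_i$ has at most $2m/L$ cosets, and for every element the condition fails for at most a proportion $8\eta_i$ of its partners.

Throughout, $(w,z)$ is uniform on $A\times B$ with probability $1/2$, and uniform on $B\times A$ otherwise.

For each place $v$ of $\mathbb K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $n_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. Let $\delta_v=1$ for archimedean $v$, and $\delta_v=0$ otherwise. Then
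$$\sum_vn_v\delta_v=1,\qquad \sum_vn_v\log|x|_v=0\quad(x\in\mathbb K^\times).$$
Put $\ell(x)=(\log|x|_v)_v$ and $\|u\|=\sum_vn_v|u_v|$. Thus $\|\ell(x)\|$ is twice the Weil height of $x$.

The real span $E_i$ of $\ell(\Gamma_i)$ has dimension at most $r_i$. By Auerbach's lemma, it has a basis of unit vectors $b_j$ whose coordinate functionals $\xi_j$ have norm 1. Put $e^{(i)}_v=\sum_j|b_{j,v}|$. For $u\in E_i$ we then have
$$\max_j|\xi_j(u)|\ge\|u\|/r_i,\qquad |u_v|\le e_v^{(i)}\|u\|,\qquad\sum_vn_ve_v^{(i)}\le r_i.\tag{3.2}$$

### 3.2. A measure space of partitions

For each place $v$ and each $t\in\mathbb R$, partition $\mathbb K$ into *cells*.

- If $v$ is nonarchimedean, use the closed balls of radius $e^t$.
- If $v$ is archimedean, embed $\mathbb K$ in $\mathbb C$ by $v$. Use a uniformly randomly rotated and translated grid of squares of diameter $e^t$.

Two points $x,y$ share a cell with probability $\varphi_v(|x-y|_ve^{-t})$ for a function $\varphi_v$ satisfying $\varphi_v(s)=0$ for $s>1$, and $1-\varphi_v(s)\le2s$.

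Let $e^{t_v}$ be the least $v$-adic diameter of a subset of density at least $\tau$ in $A$ or in $B$. Since $\tau m>1$, the number $t_v$ is finite, and it is zero for almost all $v$.

Let $\Omega$ be the space of triples $\omega=(v,t,\text{grid})$ with $t\ge t_v$. Give it the measure $n_v\,dt\,d(\text{grid})$, where the grid variable is trivial at nonarchimedean places. Unmarked integrals are over $\Omega$. Write $x\sim y$ when $x,y$ share a cell of $\omega$, and put
$$\Psi(x,y)=\int 1[x\not\sim y].$$
For $x\ne y$ we have $\Psi(x,y)=\sum_vn_v\psi_v(\log|x-y|_v)$, where
$$\psi_v(u)=\int_{-\infty}^{u-t_v}\bigl(1-\varphi_v(e^s)\bigr)\,ds .$$
The function $\chi_v(u)=\psi_v(u)-u$ is nonincreasing, 1-Lipschitz, and constant on $[t_v,\infty)$. The product formula gives
$$\Psi(x,y)=\sum_vn_v\chi_v(\log|x-y|_v)\qquad(x\ne y).\tag{3.3}$$
These sums have finitely many nonzero terms.

For a cell $Q$ of $\omega$, let $p_Q$ and $q_Q$ be the proportions of $A$ and $B$ that lie in $Q$. Define functions of $\omega$ by
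$$\kappa=\tfrac12\sum_Q(p_Q^2+q_Q^2),\qquad\kappa'=\sum_Qp_Qq_Q=\mathbb P(z\sim w),\qquad g=\min(\kappa,1-\kappa'),$$
and put $G=\int g$. Note that $\kappa'\le\kappa$ and $G\le\mathbb E\Psi(w,z)<\infty$.

A set of diameter at most $e^t$ meets at most nine cells. Since $t\ge t_v$, it follows that
$$\kappa\ge\tau^2/162,\qquad \mathbb E\Psi(w,z)=\int(1-\kappa')\ll\tau^{-2}G.\tag{3.4}$$

### 3.3. Stars and the gap principle

Call $v$ *close* for $(w,z)$ if $|z-w|_v<e^{t_v}$. For fixed $v$ and $w$, this holds for at most a proportion $9\tau$ of the partners $z$. Indeed, those partners can be split into nine sets of diameter less than $e^{t_v}$.

Call a pair *generic* if
$$\sum_{v\text{ close}}n_v\bigl(e_v^{(1)}+\delta_v\bigr)\le\eta .$$
For fixed $w$, the mean of the left side is at most $9\tau(r_1+1)\le\eta^2$.

Call a pair *$i$-good* if it is generic and its difference $a-b$ lies in $U_i$. This condition is symmetric in $w$ and $z$. By Markov's inequality, every element forms an $i$-good pair with all but a proportion $8\eta_i+\eta$ of its partners.

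For each $w$, divide its 0-good partners into classes according to $z-w$ modulo $\Gamma_0$. Divide its remaining 1-good partners according to $z-w$ modulo $\Gamma_1$. There are at most $4m/L$ classes. A class with at least $\sqrt L$ elements is a *star* of $w$. A star of the first kind is *primary*. The classes that are not stars contain at most a proportion $4/\sqrt L$ of the partners.

Let $\mathcal S$ be the event that $z$ lies in a star of $w$, and let $\mathcal S_0$ be the event that it lies in a primary star. For every $w$,
$$\mathbb P(\mathcal S\mid w)\ge1-10\eta,\qquad\mathbb P(\mathcal S_0\mid w)\ge0.95.\tag{3.5}$$

For $z,z'$ in a star of $w$, write
$$x(z)=\ell(z-w),\qquad d(z,z')=\|x(z)-x(z')\|,\qquad\alpha_z(\omega)=1[z\sim w].$$
For a nonempty subset $P$ of the star, let $x_P$ and $\alpha_P$ be the means of $x(z)$ and $\alpha_z$ over $P$.

**Lemma 6.** *Let $z,z'$ be elements, and $P,P'$ nonempty subsets, of one star of $w$.*

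*(a) If $z\ne z'$, then $\Psi(z,z')\ge\Psi(w,z)-\eta\,(d(z,z')+1)$.*

*(b) We have $\int|\alpha_P-\alpha_{P'}|\ge\|x_P-x_{P'}\|-2\eta\,\mathbb E_{P\times P'}d$. In particular $d(z,z')\le2\int|\alpha_z-\alpha_{z'}|$.*

*(c) We have $\Psi(w,z)\le2\Psi(w,z')$.*

*(d) The set of $\omega$ for which $\alpha_z(\omega)$ is not constant over $z\in P$ has measure at most $6+\sum_vn_v(\max_Px_v-\min_Px_v)$.*

*Proof.* (a) Use (3.3). If $v$ is not close for $(w,z)$, then $\chi_v(x_v(z))$ is the minimum of $\chi_v$, so nothing is lost at $v$. At every place,
$$\log|z-z'|_v\le x_v(z)+e^{(1)}_vd(z,z')+\delta_v.$$
So the loss at a close place is at most $e_v^{(1)}d(z,z')+\delta_v$. Sum over the close places and use genericity.

(b) At a fixed $v$, the integral of $\alpha_{z'}-\alpha_z$ over $t$ and the grid is $\psi_v(x_v(z))-\psi_v(x_v(z'))$. This differs from $x_v(z)-x_v(z')$ by $\chi_v(x_v(z))-\chi_v(x_v(z'))$. That error vanishes unless $v$ is close for $(w,z)$ or $(w,z')$, so
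$$\sum_vn_v\bigl|\chi_v(x_v(z))-\chi_v(x_v(z'))\bigr|\le2\eta\,d(z,z').\tag{3.6}$$
Now average over $P\times P'$, take absolute values, and sum over $v$.

(c) By (3.3), (3.6) and (b),
$$|\Psi(w,z)-\Psi(w,z')|\le4\eta\int|\alpha_z-\alpha_{z'}|\le4\eta\bigl(\Psi(w,z)+\Psi(w,z')\bigr).$$

(d) Fix $v$, and let $u_-$ and $u_+$ be the minimum and maximum of $x_v$ on $P$. For $t<u_-$, the cell of $w$ misses $P$. For $t>u_+$ and nonarchimedean $v$, it contains $P$. For archimedean $v$, the grid cuts the disc of radius $e^{u_+}$ about $w$ with probability at most $6e^{u_+-t}$. Integrate this over $t>u_+$, and sum over $v$. ∎

### 3.4. Primary stars are spread out

When $z$ belongs to a class, let $z'$ be an independent uniform element of that class. Define
$$\sigma=\mathbb E\bigl[1_{\mathcal S_0}d(z,z')\bigr].$$

**Lemma 7.** *We have $G+1\ll\sigma$.*

*Proof.* **First we show $G\ll\sigma+1$.** For distinct $z,z'$ in a star,
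$$\Psi(w,z)-\Psi(z,z')=\int1[z\sim z'\not\sim w]-\int1[z\sim w\not\sim z'].$$
Lemma 6(a) and (d) therefore give $\int1[z\sim z'\not\sim w]\ll d(z,z')+1$. So it suffices to prove, for every $\omega$, that
$$\mathbb P(\mathcal S_0,\ z\ne z',\ z\sim z'\not\sim w)\gg g.\tag{3.7}$$

Suppose some cell $Q$ has $p_Q,q_Q\ge1/2$. For each $w\notin Q$, (3.5) gives $\mathbb P(\mathcal S_0,\ z\in Q\mid w)\ge0.45$. By Cauchy–Schwarz,
$$\mathbb P(\mathcal S_0,\ z\ne z',\ z,z'\in Q\mid w)\ge0.45^2-L^{-1/2}.$$
Since $2\mathbb P(w\notin Q)\ge1-p_Qq_Q\ge g$, this proves (3.7).

Otherwise every cell has $\min(p_Q,q_Q)<1/2$. If, say, $p_Q\ge q_Q$, then each $z\in A\cap Q$ forms a 0-good pair with a set of $w\notin Q$ of density at least $0.45$ in $B$. Hence, for every cell,
$$\mathbb P\bigl((w,z)\text{ is 0-good},\ z\in Q,\ w\notin Q\bigr)\ge\max(p_Q,q_Q)/5 .$$
Apply Cauchy–Schwarz, conditioning on $w$ and the class of $z$, and sum over $Q$. This gives
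$$\mathbb P\bigl((w,z)\text{ is 0-good},\ z\sim z'\not\sim w\bigr)\ge\kappa/25.$$
Removing the small classes and the event $z=z'$ costs at most $5/\sqrt L$. By (3.1) and (3.4), this again proves (3.7).

**Next we show $\sigma\gg1$.** Let $k(\gamma)$ be the mean of $1-\frac2\pi|\arg\zeta|$ over the conjugates $\zeta$ of $\gamma$, where $|\arg\zeta|\le\pi$. This function of $\zeta$ has mean zero on the unit circle. By Bilu's theorem, there are an absolute $c>0$ and a fixed finite set $Z$ such that $k(\gamma)\le0.01$ whenever $\|\ell(\gamma)\|\le c$ and $\gamma\notin Z$. Taking $\gamma=(z'-w)/(z-w)$, we obtain
$$\mathbb E\bigl[1_{\mathcal S_0}k(\gamma)\bigr]\le0.01+\sigma/c+|Z|/\sqrt L.\tag{3.8}$$

For a lower bound, fix an embedding of $\mathbb K$ in $\mathbb C$ and an angle $\theta$. Put $h(x)=\operatorname{Re}(e^{i\theta}x)$ and $s(w,z)=\operatorname{sgn}h(z-w)$. The mean of $s(w,z)s(w,z')$ over all embeddings and angles is $k(\gamma)$.

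For almost every $\theta$, the function $h$ separates the distinct numbers in $A\cup B$. Choose a threshold, different from all these values of $h$, such that the proportions $p$ of $A$ and $q$ of $B$ above it satisfy $|p+q-1|\le1/m$. Let $\epsilon(x)$ be $1$ if $h(x)$ is below the threshold, and $-1$ if it is above. By the symmetry of $(w,z)$,
$$\mathbb E[s(w,z)\epsilon(w)]=\tfrac12\mathbb E\bigl[s(w,z)(\epsilon(w)-\epsilon(z))\bigr]=p(1-q)+q(1-p)\ge0.49 .$$
Hence $\mathbb E[1_{\mathcal S_0}s(w,z)\epsilon(w)]\ge0.44$. Condition on $w$ and the star, and apply Cauchy–Schwarz, to get
$$\mathbb E[1_{\mathcal S_0}s(w,z)s(w,z')]\ge0.44^2.$$
The left side of (3.8) is therefore at least $0.19$. Since $L$ is large, $\sigma\gg1$. ∎

### 3.5. Splitting the primary stars

Let $F$ be a primary star. Put $\sigma_F=\mathbb E_{F\times F}\,d$ and $N(z)=\|x(z)-x_F\|$. Then $x(z)-x_F\in E_0$, and
$$\sigma_F/2\le\mathbb E_FN\le\sigma_F.$$

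If $\sigma_F>0$, split $F$ into *pieces* according to

- the least integer $j\ge0$ with $N(z)\le2^j\sigma_F$, and
- the index and sign of an Auerbach coordinate of $x(z)-x_F$ of largest modulus, with ties broken arbitrarily.

Since $N(z)\le|F|\sigma_F$, there are $O(r_0\log|F|)$ pieces. Every other star is left as a single piece.

For a piece $P$ of $F$, put $\pi_P=|P|/|F|$, and define
$$V_F(\omega)=\sum_P\pi_P(\alpha_P-\alpha_F)^2=\tfrac12\sum_{P,P'}\pi_P\pi_{P'}(\alpha_P-\alpha_{P'})^2 .$$

Suppose $F$ is primary and $\sigma_F>0$. By (3.2), each piece satisfies $\|x_P-x_F\|\ge\mathbb E_PN/r_0$. Lemma 6(b) and convexity of the norm give
$$\sum_{P,P'}\pi_P\pi_{P'}\int|\alpha_P-\alpha_{P'}|\ge\sum_P\pi_P\|x_P-x_F\|-2\eta\sigma_F\ge\frac{\sigma_F}{4r_0}.$$

For a piece $P$ with parameter $j$, put $T_P=2^j\sigma_F+1$. Then $\sum_P\pi_PT_P\le3\sigma_F+1$. Apply Lemma 6(d) to $P\cup P'$ and use (3.2). This shows that $\alpha_P-\alpha_{P'}$ is supported on a set of measure $O(r_0(T_P+T_{P'}))$. Cauchy–Schwarz now gives
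$$\int V_F\gg\frac{\sigma_F^2}{r_0^3(\sigma_F+1)},$$
which also holds when $\sigma_F=0$.

Put $V(\omega)=\mathbb E[1_{\mathcal S_0}V_F(\omega)]$, where $F$ is the star containing $z$. The function $s^2/(s+1)$ is convex on $[0,\infty)$, and $\sigma\gg1$. Hence
$$\int V\gg r_0^{-3}\sigma.\tag{3.9}$$

### 3.6. The contradiction

On $\mathcal S$, let $z''$ be an independent uniform element of the piece containing $z$. Consider
$$\mathcal I=\mathbb E\bigl[1_{\mathcal S}(\Psi(w,z)-\Psi(z,z''))\bigr]=\int\bigl(\mathbb P(\mathcal S,\,z\sim z'')-\mathbb P(\mathcal S,\,z\sim w)\bigr).$$

**Upper bound.** On $\mathcal S$, the pairs $(w,z)$ and $(w,z'')$ have the same law. So Lemma 6(b) gives
$$\mathbb E[1_{\mathcal S}d(z,z'')]\le2\int\mathbb P(\mathcal S,\ \alpha_z\ne\alpha_{z''})\le4\int\min(\kappa',1-\kappa')\le4G.$$
By Lemma 6(a), the event $z\ne z''$ contributes at most $\eta(4G+1)$ to $\mathcal I$.

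Given a star $F$, the probability that $z=z''$ is the number of its pieces divided by $|F|$. This is $O(r_0L^{-1/4})$. By Lemma 6(c), (3.4) and (3.1), the event $z=z''$ contributes
$$O\bigl(r_0L^{-1/4}\,\mathbb E\Psi(w,z)\bigr)=O(\eta G).$$
Thus
$$\mathcal I\le O\bigl(\eta(G+1)\bigr).\tag{3.10}$$

**Lower bound.** Fix $\omega$. For a set $P$, let $c_P$ be the vector of its proportions in the cells, and let $|\cdot|$ be the Euclidean norm. Let $S_w$ be the union of the stars of $w$, and let $\alpha_{S_w}$ be its proportion in the cell of $w$. With $P$ and $F$ denoting the piece and star of $z$,
$$
\mathbb P(\mathcal S,\,z\sim z'')=\mathbb E\bigl[1_{\mathcal S}|c_P|^2\bigr]
=\mathbb E\bigl[1_{\mathcal S}(|c_F|^2+|c_P-c_F|^2)\bigr]
\ge\mathbb E\bigl[1_{\mathcal S}|c_{S_w}|^2\bigr]+V.
$$
The inequality uses convexity, and the fact that $\alpha_P-\alpha_F$ is a coordinate of $c_P-c_F$. So the integrand of $\mathcal I$ is at least $V+W$, where
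$$W=\mathbb E\bigl[1_{\mathcal S}(|c_{S_w}|^2-\alpha_{S_w})\bigr].$$
We claim that
$$W\ge-O(\sqrt\eta\,g).\tag{3.11}$$

Condition first on $z\in A$. Each $z$ forms a 1-good pair with all but a proportion $9\eta$ of its partners, and the small classes have total probability at most $4/\sqrt L$. Under this conditioning, Cauchy–Schwarz gives
$$\mathbb E\bigl[1_{\mathcal S}|c_{S_w}|^2\bigr]\ge\sum_Q\mathbb P(\mathcal S,\,z\in Q)^2\ge(1-18\eta)\sum_Qp_Q^2-8/\sqrt L .$$
Average this with the corresponding inequality for $z\in B$. Using $\kappa'\le\kappa$, (3.1) and (3.4), we obtain
$$W\ge(1-18\eta)\kappa-8/\sqrt L-\kappa'\ge-O(\eta\kappa).$$
This proves (3.11) when $1-\kappa'\ge\sqrt\eta$.

Suppose instead that $1-\kappa'<\sqrt\eta$, so that $g=1-\kappa'$. Since $\kappa'\le\max_Qp_Q$, some cell $Q$ has $p_Q\ge1-g$. Since $\kappa'\le q_Q+1-p_Q$, this cell also has $q_Q\ge1-2g$. Put
$$\beta=\mathbb P(w\notin Q)=\mathbb P(z\notin Q)\le2g.$$
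Let $\beta_w$ be the proportion of $S_w$ outside $Q$. Then $\beta_w\le3g$ and $\mathbb E[1_{\mathcal S}\beta_w]\le\beta$. Moreover,
$$
|c_{S_w}|^2-\alpha_{S_w}\ge
\begin{cases}
(1-\beta_w)^2-(1-\beta_w)\ge-\beta_w,&w\in Q,\\
(1-\beta_w)^2-\beta_w\ge1-9g,&w\notin Q.
\end{cases}
$$
By (3.5),
$$W\ge-\beta+\beta(1-10\eta)(1-9g)\ge-O(\sqrt\eta\,g).$$
This completes the proof of (3.11).

Combining (3.9), (3.10), (3.11) and Lemma 7 gives
$$r_0^{-3}\sigma\ll\int V\ll\sqrt\eta\,(G+1)\ll r_0^{-C_0/2}\sigma.$$
Here $0<\sigma<\infty$ and $r_0\ge2$, and the implied constants do not depend on $C_0$. For large $C_0$ this is a contradiction, and Proposition 5 follows. ∎

## 4. Proof of Theorem 1

We may assume $n\ge2$. Replacing $B$ by $-B$, it suffices to prove the theorem with $A-B$ in place of $A+B$.

We first reduce to a number field. Consider the $\mathbb Q$-algebra generated by the elements of $A\cup B$, their inverses, and the inverses of all nonzero differences of elements of $A\cup B\cup(A-B)\cup(A/B)$. By the Nullstellensatz, its quotient by a maximal ideal is a number field $\mathbb K$. The quotient map preserves all the cardinalities and multiplicities in the theorem. So we may assume $A,B\subset\mathbb K^\times$.

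Apply Proposition 4 in $\mathbb K^\times$ with parameter $\eta_0/2$, obtaining a group $\Gamma_0$ and a bound $r_0$. Put $\eta_1=r_0^{-C_0}\le\eta_0$. Apply it again with parameter $\eta_1/2$, obtaining a group $\Gamma'$ and a bound $R'$. Put
$$\Gamma_1=\Gamma_0\Gamma',\qquad r_1=r_0+R',\qquad L=(r_1/\eta_1)^{C_0}.$$
The numbers $r_1$, $1/\eta_1$ and $L$ are all at most $e^{O(\sqrt{\log n})}$. It therefore suffices to show that at least $\eta_1|A||B|/4$ pairs satisfy
$$r_{A/B}(a/b)\le r_1L|A-B|/m.\tag{4.1}$$

If $m\le L$, every pair satisfies (4.1). Suppose that $m>L$ and that fewer than $\eta_1|A||B|/4$ pairs do. The proportion of pairs with $a=b$ is at most $1/m\le\eta_1/4$.

Fix $i\in\{0,1\}$. By (2.1), all but a proportion $\eta_i$ of the pairs have $a\ne b$ and
$$\#\{\gamma\in\Gamma_i:(\gamma a,\gamma b)\in A\times B\}\ge L|A-B|/m .$$
For such a pair, the numbers $\gamma a-\gamma b$ are distinct elements of $(A-B)\cap(a-b)\Gamma_i$. At most $m/L$ cosets of $\Gamma_i$ can contain this many elements of $A-B$. As this holds for both values of $i$, it contradicts Proposition 5.

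This proves the first assertion of Theorem 1. The second follows by dividing the number of pairs by the bound on their multiplicity. ∎

## 5. Product sets

In this section $n=|A|$, and $\lesssim$ hides an absolute constant and a fixed power of $\log(4n)$. The next proposition improves Solymosi's inequality when $A$ is nearly invariant under multiplication by a large set $F$. Theorem 1 will supply $F$.

**Proposition 8.** *Let $A,F\subset\mathbb R_{>0}$ be finite and nonempty. Put $\rho=|AF|/n$ and $D=|F|/\rho^4$. Then*
$$|A+A|^2|AA|\gtrsim n^4\min\bigl(D^{1/5},\,n^2/|AA|\bigr).$$

*Proof.* Write $\mathsf E(X)=\sum_\lambda r_{X/X}(\lambda)^2$ for the multiplicative energy. By Cauchy–Schwarz, $\mathsf E(X)\ge|X|^4/|XX|$.

**Regularisation.** Put $\varepsilon=1/(10\log(4n))$ and $A_0=A$. Define successively
$$\Pi^{(i)}=\Bigl\{x:r_{A_iF}(x)\ge\frac{\varepsilon|F|}{4\rho}\Bigr\},\qquad A_{i+1}=\bigl\{a\in A_i:|aF\cap\Pi^{(i)}|\ge\tfrac34|F|\bigr\}.$$
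At most $\varepsilon n|F|/4$ pairs in $A_i\times F$ have product outside $\Pi^{(i)}$. Hence $|A_i\setminus A_{i+1}|\le\varepsilon n$.

For $i\le5\log(4n)$ we thus have $|A_i|\ge n/2$ and $n^2/4\le\mathsf E(A_i)\le n^3$. The energy cannot halve at every one of these steps. So for some $i$, the set $X=A_{i+1}$ satisfies
$$|X|\ge n/2,\qquad \mathsf E(X)\ge\mathsf E(A_i)/2.$$

Write $\Pi=\Pi^{(i)}$. By Cauchy–Schwarz, each equation $a_1/a_2=c\,a_3/a_4$ has at most $\mathsf E(A_i)$ solutions in $A_i$. Representing the elements of $\Pi$ as products therefore gives
$$\mathsf E(\Pi)\le\Bigl(\frac{4\rho}{\varepsilon|F|}\Bigr)^4|F|^4\,\mathsf E(A_i)\lesssim\rho^4\,\mathsf E(X).$$

Put $X_\lambda=X\cap\lambda^{-1}X$ and $\Pi_\lambda=\Pi\cap\lambda^{-1}\Pi$. By dyadic pigeonholing, there are $t\ge1$ and a set $\Lambda$ of slopes with
$$t\le|X_\lambda|<2t\quad(\lambda\in\Lambda),\qquad|\Lambda|t^2\gtrsim\mathsf E(X)\gg n^4/|AA|.\tag{5.1}$$
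Since $\sum_\lambda|\Pi_\lambda|^2=\mathsf E(\Pi)$, we may discard at most half of $\Lambda$ so that $|\Pi_\lambda|\lesssim\rho^2t$ for all $\lambda\in\Lambda$.

Each $a\in X_\lambda$ has $af\in\Pi_\lambda$ for at least $|F|/2$ elements $f\in F$. In particular $t\gtrsim|F|/\rho^2\ge D$.

**An incidence bound.** Let $\lambda\in\Lambda$ and $N\ge1$. Let $Y,Z\subset\mathbb R$ satisfy $|Y|\le2t$ and $|Z|\le2Nt$. Let $S$ be the number of pairs $(a,y)\in X_\lambda\times Y$ with $a+y\in Z$.

Consider the points $F^{-1}\times Z$ and the lines $u\mapsto\pi u+y$, where $\pi\in\Pi_\lambda$ and $y\in Y$. Taking $\pi=af$ and $u=1/f$ gives at least $S|F|/2$ incidences. By Szemerédi–Trotter,
$$S\lesssim\frac{(|F|N\rho^2t^3)^{2/3}}{|F|}+Nt+\frac{\rho^2t^2}{|F|}\lesssim t^2\bigl(N^{2/3}D^{-1/3}+N/D\bigr).\tag{5.2}$$

**Clusters of slopes.** Let $2\le N\le|\Lambda|$. Form $\lfloor|\Lambda|/N\rfloor$ disjoint clusters, each consisting of $N$ consecutive slopes of $\Lambda$. Put $P_\lambda=\{(a,\lambda a):a\in X_\lambda\}$.

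For distinct $\lambda_1,\lambda_2$ in a cluster, $P_{\lambda_1}+P_{\lambda_2}$ consists of at least $t^2$ points of $(A+A)\times(A+A)$. Their slopes lie between $\lambda_1$ and $\lambda_2$, so different clusters give disjoint sets of points.

Suppose the point $(a_1+a_2,\lambda_1a_1+\lambda_2a_2)$ also arises from another unordered pair $\{\lambda_3,\lambda_4\}$ of distinct slopes in the cluster. Label this pair so that $\lambda_3\notin\{\lambda_1,\lambda_2\}$. Applying the map $(x,y)\mapsto y-\lambda_3x$ gives
$$(\lambda_1-\lambda_3)a_1+(\lambda_2-\lambda_3)a_2\in\bigcup_{\lambda\text{ in the cluster}}(\lambda-\lambda_3)X_\lambda .$$
The union has at most $2Nt$ elements. Divide by $\lambda_1-\lambda_3$, apply (5.2), and sum over $\lambda_3$. The number of points of $P_{\lambda_1}+P_{\lambda_2}$ shared with another pair is then
$$\lesssim t^2\bigl(N^{5/3}D^{-1/3}+N^2/D\bigr).$$
The number of shared points is therefore at most $t^2/2$ if $N\le D^{1/5}/(C\log^C(4n))$ for a large absolute constant $C$. If $N=2$, there are no shared points at all. In either case,
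$$|A+A|^2\ge\Bigl\lfloor\frac{|\Lambda|}N\Bigr\rfloor\binom N2\frac{t^2}2\gg N|\Lambda|t^2.$$

Taking $N$ as large as permitted gives
$$|A+A|^2\gtrsim|\Lambda|t^2\min(D^{1/5},|\Lambda|).$$
This also holds trivially when $|\Lambda|=1$. Finally, (5.1) and $t\le n$ give $|\Lambda|\gtrsim n^2/|AA|$, and the proposition follows. ∎

**Proof of Theorem 3.** Passing to a subset of positive proportion, and changing sign if necessary, we may assume $A\subset\mathbb R_{>0}$. Write $|A+A|=Kn$ and $|AA|=Mn$.

Put $F_\lambda=A\cap\lambda A$, so that $|F_\lambda|=r_{A/A}(\lambda)$. Let $\Lambda_0$ be the set of $\lambda\in A/A$ with $|F_\lambda|\le\Theta K$. By Theorem 1,
$$\sum_{\lambda\in\Lambda_0}|F_\lambda|\ge n^2/\Theta.$$
The Katz–Koester inclusion $AF_\lambda\subset AA\cap\lambda AA$ gives
$$\sum_\lambda|AF_\lambda|\le|AA|^2=M^2n^2 .$$
Hence some $F=F_\lambda$ with $\lambda\in\Lambda_0$ satisfies $|AF|\le\Theta M^2|F|$. For this $F$,
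$$D=\frac{|F|\,n^4}{|AF|^4}\ge\frac{n^4}{\Theta^7M^8K^3}.$$

Proposition 8 says that $K^2M\gtrsim n\min(D^{1/5},n/M)$. If the minimum is $n/M$, then $KM\gtrsim n$. Otherwise
$$K^{10}M^5\gtrsim\frac{n^9}{\Theta^7M^8K^3},$$
so $(KM)^{13}\ge n^{9-o(1)}$. In both cases $|A+A||AA|=KMn^2\ge n^{35/13-o(1)}$. ∎

## References

[ADJ] A. Anshu, V. K. Devabathini, R. Jain, *Quantum communication using coherent rejection sampling*, Phys. Rev. Lett. 119 (2017).

[Bi] Yu. Bilu, *Limit distribution of small points on algebraic tori*, Duke Math. J. 89 (1997), 465–476.

[BK] M. Bateman, N. H. Katz, *Structure in additively nonsmoothing sets*, preprint, 2011.

[Bl] T. F. Bloom, *Control and its applications in additive combinatorics*, arXiv:2501.09470.

[BL] A. Basit, B. Lund, *An improved sum-product bound for quaternions*, SIAM J. Discrete Math. 33 (2019).

[BS] F. Beukers, H. P. Schlickewei, *The equation $x+y=1$ in finitely generated groups*, Acta Arith. 78 (1996).

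[BSSZ] T. F. Bloom, W. Sawin, C. Schildkraut, D. Zhelezov, *The sum-product conjecture is false for real numbers*, arXiv:2605.28781.

[Co] A. Cohen, *Moderate-doubling sets in $\mathbb F_2^n$ intersect subspaces*, arXiv:2512.19884.

[Cu] A. Cushman, *A note on the sum-product problem and the convex sumset problem*, preprint, 2025.

[El] G. Elekes, *On the number of sums and products*, Acta Arith. 81 (1997), 365–367.

[GGMT] W. T. Gowers, B. Green, F. Manners, T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025).

[KS] S. V. Konyagin, I. D. Shkredov, *On sum sets of sets having small product set*, Proc. Steklov Inst. Math. 290 (2015).

[Mu] A. Mudgal, *An Elekes–Rónyai theorem for sets with few products*, Int. Math. Res. Not. (2024).

[OSS] K. I. Olmezov, A. S. Semchankau, I. D. Shkredov, *On popular sums and differences of sets with small products*, arXiv preprint, November 2019.

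[RS] M. Rudnev, S. Stevens, *An update on the sum-product problem*, Math. Proc. Cambridge Philos. Soc. 173 (2022).

[So] J. Solymosi, *Bounding multiplicative energy by the sumset*, Adv. Math. 222 (2009), 402–408.

[ST] E. Szemerédi, W. T. Trotter, *Extremal problems in discrete geometry*, Combinatorica 3 (1983), 381–392.

[ZWZ] K. Zhang, Y. Wang, Y. Zeng, *A refined sum–product estimate via higher energies*, arXiv:2609.25711.
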